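\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Th}[Lem]{Theorem}
\newtheorem{Prop}[Lem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\ph}[1]{\langle #1\rangle}

\begin{document}
\title[The devil's staircase of the ANNNI model]{The devil's staircase of the
ANNNI model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional ANNNI model near its multiphase point, at a
fixed low temperature and for arbitrary ferromagnetic couplings $J_0,J_1$.
The Fisher--Selke sequence of phases $\ph{2^j3}$ stops at
$j\sim\pi e^{4\beta J_0}$, and the wave number then jumps to that of the
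antiphase. The model nevertheless has infinitely many phases. Over all but a
vanishing fraction of this range of $j$, the wave number follows a complete
devil's staircase. In particular there are incommensurate Gibbs states at
every sufficiently low temperature.
\end{abstract}
\maketitle

\section{Introduction and results}

We consider spins $\sigma_v=\pm1$ at the sites $v=(\xi,k)$ of $\Z^2\times\Z$.
The sites with a given $k$ form \emph{layer} $k$. The axial
next-nearest-neighbor Ising (ANNNI) model has the formal Hamiltonian
\begin{equation}
\mathcal H=-J_0\sum_{k,\langle\xi,\xi'\rangle}\sigma_{\xi,k}\sigma_{\xi',k}
-J_1\sum_{\xi,k}\sigma_{\xi,k}\sigma_{\xi,k+1}
+J_2\sum_{\xi,k}\sigma_{\xi,k}\sigma_{\xi,k+2},
\end{equation}
where $J_0,J_1,J_2>0$. We keep $J_0$ and $J_1$ fixed, and put
\begin{equation}
t=e^{-4\beta J_0},\qquad u=\beta(4J_2-2J_1),\qquad
x=e^{-4\beta J_2}=e^{-u}t^{J_1/(2J_0)} .
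\end{equation}
A nearest neighbor bond is \emph{broken} if its two spins differ. A site is a
\emph{defect} if both its vertical bonds are broken. Up to a constant, the
Boltzmann weight is
\begin{equation}\label{weight}
t^{N_0/2}\,e^{uN_1}\,x^{N_2},
\end{equation}
where $N_0$, $N_1$ and $N_2$ count the broken horizontal bonds, the broken
vertical bonds and the defects.

Consider a configuration equal to a constant $a_k$ on each layer $k$. A maximal
run of $n$ equal signs in the sequence $a$ is an \emph{$n$-band}, and $a$ is
\emph{admissible} if it has no 1-band. At the multiphase point $u=0$ every
admissible sequence is a ground state. The problem is to find those which
survive at positive temperature. As usual, $\ph{2^j3}$ is the periodic pattern
of $j$ 2-bands followed by one 3-band, and $\ph2$ is the antiphase. The number
of 2-bands between two successive 3-bands is called a \emph{gap}.

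We recall what is known. Fisher and Selke \cite{FS} found by a formal expansion
that all the phases $\ph{2^j3}$ issue from the multiphase point. Fisher and
Szpilka \cite{FSz} computed, again formally, the interactions of two and of
three 3-bands. They predicted that at a fixed temperature the sequence stops at
a finite $j$, and that some mixed phases $\ph{2^j32^{j+1}3}$ appear. Whether
these split further was left open, see \cite{Y}, and the truncated staircase is
often called ``harmless'' \cite{ZC}. Rigorous results are due to Dinaburg,
Mazel and Sinai \cite{DS,Ma,DMS}. To our knowledge they reach only finitely
many phases at any given temperature. They do not decide whether the sequence
stops, whether there are infinitely many phases, or whether there are
incommensurate states. We answer these three questions.

We shall see in Section~\ref{CL} that, in a translation invariant Gibbs state
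$\mu$, each layer has a prevailing sign $a_k$, its \emph{label}, with
\begin{equation}\label{close}
\mu(\sigma_{\xi,k}\ne a_k\mid a)\le t^{1/3}.
\end{equation}
Put $m_k=1$ if $a_{k+1}\neq a_k$, and $m_k=0$ otherwise. The law of the
sequence $m$ is the \emph{structure} of $\mu$, and the mean of $m_0$ is its
\emph{density}. Let $\St_\rho$ be the law of the Sturmian sequence
\[
m_k=\lfloor(k+1)\rho+\theta\rfloor-\lfloor k\rho+\theta\rfloor,
\qquad\theta\text{ uniform on }[0,1).
\]
It describes a square wave of wave number $\pi\rho$. We say that the model is
\emph{in the phase} $\St_\rho$ if every translation invariant Gibbs state has
this structure. For real $j\geq0$ let
\begin{equation}
\rho_j=\frac{j+1}{2j+3},\qquad\text{and let}\qquad j_*=\frac\pi t .
\end{equation}
For integer $j$, $\St_{\rho_j}$ is $\ph{2^j3}$. The antiphase is $\St_{1/2}$.

\begin{Th}\label{main}
Let $J_0,J_1>0$ and $0<\epsilon<1/4$. There is $\beta_0$ such that the
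following hold for each $\beta>\beta_0$, as $u$ varies in $[-1,1]$.
\begin{enumerate}
\item In a translation invariant Gibbs state, almost surely no gap exceeds
$(1+\epsilon)j_*$. For some $u$, a state with structure $\ph2$ coexists with a
state of density at most $\rho_{(1+\epsilon)j_*}$.
\item For each integer $1\le j\le(1-\epsilon)j_*$, the model is in the phase
$\ph{2^j3}$ on a nonempty open interval of $u$.
\item There are a closed interval $I$ and a continuous nondecreasing map $\rho$
of $I$ onto $[\rho_{\epsilon j_*},\rho_{(1-\epsilon)j_*}]$ such that the model
is in the phase $\St_{\rho(u)}$ for $u\in I$. Each rational value is taken on
an interval of positive length, and each irrational value at a single point.
The set of $u\in I$ with $\rho(u)$ irrational has Hausdorff dimension zero.
\item If $u\in I$ and $\rho(u)$ is irrational, no extremal Gibbs state is
periodic.
\end{enumerate}
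\end{Th}

\noindent{\bf Remarks:}
\begin{enumerate}
\item All these transitions lie in the window $3t^2\le u\le5t^2$. Below it the
labels have no 2-band, and above it the phase is $\ph2$.
\item By \eqref{close}, in the phase $\St_\rho$ the correlation
$\mu(\sigma_{0,0}\sigma_{\xi,k})$ is within $4t^{1/3}$ of
$1-2\dist(k\rho,2\Z)$, for all $\xi$ and $k$. For irrational $\rho$ this is
incommensurate long range order. Non-periodic order at positive temperature
has been obtained for specially constructed interactions, of infinite range in
three dimensions \cite{EMZ} and of finite range in four \cite{MT}.
\item The theorem does not list the phases with mean gap within $\epsilon j_*$
of $j_*$, nor the mixed phases with mean gap below $\epsilon j_*$. It does not
assert that the labels determine the Gibbs state.
\end{enumerate}

The starting point is the work of Alexander, Dunlop and Miracle-Sol\'e
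\cite{ADM} on layering of an SOS interface. They attach a restricted ensemble
to each of infinitely many competing ground states. Two such ensembles differ
only through long columns of excitations. When the columns are sorted by their
cross section, an unknown sum factors out, and the sign of the free energy
difference can be read off. The temperature in \cite{ADM} depends on the length
of the column. For the SOS model this restriction was removed by Lacoin
\cite{La}, with the help of monotonicity, which the ANNNI model lacks. Here we
factor at every thin cross section. This gives a renewal equation, as in
Ornstein--Zernike theory \cite{CIV}, valid for all lengths at one temperature.
Its solution rotates slowly along a run of 2-bands, which is the oscillation
found in \cite{FSz}. Each 3-band resets the angle of rotation. For this reason
the interactions of any number of 3-bands have the same sign, and a full
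staircase results.

Some further ideas are borrowed. The reduction of layered phases to ground
states of a one-dimensional energy is due to Holick\'y and Zahradn\'\i k
\cite{HZ}. We prove the version that we need, grouping contours by scale in the
manner of Fr\"ohlich and Spencer \cite{FSp}. The passage from chessboard
estimates to all translation invariant states follows Biskup and Koteck\'y
\cite{BK}. The one-dimensional arguments at the end are those of Aubry--Mather
theory and ergodic optimization \cite{AL,Bo}.

We shall choose in turn a large absolute constant $A$, a large integer $H$
depending on $J_1/J_0$, a small $\lambda>0$, and finally $\beta_0$. Constants
$C$ depend at most on $A,H,\epsilon$. The symbol $o(\cdot)$ refers to
$\beta\to\infty$, uniformly in the labels and in all lengths, except in
$o(L^2)$, which refers to a side $L\to\infty$.

\section{Contours and labels}\label{CL}

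\begin{Lem}\label{chess}
Let $\mu$ be a translation invariant Gibbs state, and $\mathcal I$ the
$\sigma$-field of events invariant under horizontal translations. Almost
surely, for every finite set $S$ of horizontal bonds and every site $v$,
\begin{equation}\label{peierls}
\mu(\text{all bonds of $S$ are broken}\mid\mathcal I)\le t^{|S|/10},\qquad
\mu(v\text{ is a defect}\mid\mathcal I)\le x^{1/5}.
\end{equation}
\end{Lem}

\begin{proof}
Let $Z_N$ be the sum of \eqref{weight} over a stack of $N$ layers, each a torus
of even side with $n$ sites, with free top and bottom. As $x\le1$ and
$|u|\le1$, we have $Z_{N+N'}\le e^nZ_NZ_{N'}$. So
$\Lambda=\lim Z_N^{1/N}\in[1,(2e)^n]$ exists, and $Z_N\ge e^{-n}\Lambda^N$.

We claim that $Z_N\le C^n\Lambda^N$. Call a layer calm if its horizontal weight
is at least $e^{-4n}$, and let $Z_N'$ be the sum over stacks whose first and
last layers are calm. Two such stacks can be joined by inserting a copy of the
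last layer of one, two layers of plus spins, and a copy of the first layer of
the other. This creates no defect and multiplies the weight by at least
$e^{-10n}$. Hence $Z_N'\le e^{10n}\Lambda^{N+4}$. Summing over an outer layer
which is not calm gives a factor at most $(2e^{-3})^n\le1/2$. Thus
$Z_N\le1+4\max_{N'\le N}Z'_{N'}$, and the claim follows.

By deleting the layers concerned, we now see that $r$ given layers all have at
least $n/2$ broken bonds with probability at most $(Ct^{1/4})^{nr}$. The
measure is reflection positive in vertical planes of sites, since horizontal
interactions join only nearest neighbors. So the chessboard estimate
\cite{FILS} applies: if events $E_p$ depend on the four columns over distinct
unit squares $p$, then $P(\bigcap E_p)\le\prod P(\bar E_p)^{1/n}$, where
$\bar E_p$ is the intersection of all reflected images of $E_p$. Assign the
bonds of $S$ to squares containing them, at most two per square in each layer.
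A bond has $n/2$ images. Hence $S$ is broken with probability at most
$(Ct^{1/4})^{|S|/2}\le t^{|S|/9}$. In the same way, $r$ given sites are all
defects with probability at most $(Cx^{1/4})^r$.

Let $E$ be one of the events in \eqref{peierls}, let $q$ be $t^{|S|/9}$ or
$Cx^{1/4}$ accordingly, and let the integer $M$ exceed the diameter of the
support of $E$. It suffices to show that $\mu(E\mid\mathcal I)\le eq$. Suppose
that $\mu(E\mid\mathcal I)>\vartheta>eq$ with positive probability. For a large
multiple $L$ of $M$, call $k\in M\Z\cap[0,L)$ bad if at least a fraction
$\vartheta$ of the translates of $E$ by $[0,L)^2\times\{k\}$ occur. By the
ergodic theorem there is $c>0$ such that, with $\mu$-probability at least $c$,
at least $cL$ values are bad. For bad $k$, the fraction $\vartheta$ is reached
on some coset of $M\Z^2$. So in the finite system of side $2L$ the same event
has probability at most
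$2^L[M^2(eq/\vartheta)^{\vartheta L^2/M^2}]^{cL}$. By the DLR equations the two
probabilities differ by a factor $e^{O(L^2)}$, a contradiction.
\end{proof}

A \emph{contour} $\gamma$ is a finite connected set of dual edges in one layer,
with even degree at each vertex. It is created by flipping a unique finite set
of spins. Its \emph{box} $\bar\gamma$ is the smallest box of sites containing
that set, enlarged by one site horizontally and by two layers vertically. The
length $|\gamma|$ is even, and a \emph{unit contour} has length $4$. A family
$\Gamma$ is \emph{compatible} if its contours share no vertex. We write
$\bar\Gamma$ for the union of its boxes. Its \emph{clusters} are its components
under intersection of boxes. Different clusters do not interact.

By \eqref{peierls} and the Peierls argument, almost surely the broken
horizontal bonds form finite contours, and each site lies in finitely many
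boxes. Erasing all contours leaves a constant $a_k$ in layer $k$. These are the
labels, and \eqref{close} holds. They are measurable for $\mathcal I$ and for
the tail $\sigma$-field. Thus, for almost every $a$,
\[
\nu=\mu(\,\cdot\mid a)
\]
is a Gibbs state obeying the bounds \eqref{peierls}. The second bound, with
\eqref{close}, shows that $a$ is admissible.

From now on, diameters, balls and distances between sets of sites refer to
\[
d\big((\xi,k),(\xi',k')\big)=
\max\Big(\frac{|\xi-\xi'|_\infty}{AH},\frac{|k-k'|}H\Big).
\]
A contour is \emph{small} if $|\gamma|\le AH$, and \emph{large} otherwise. The
box of a small contour has diameter at most $1/2$, and always
\begin{equation}\label{diam}
\diam\bar\gamma\le4\max(|\gamma|,A)/(AH)\le|\gamma|/H .
\end{equation}
There are at most $C^l$ chains of contours of total length $l$ which start at a
given site and have consecutive boxes intersecting. Hence
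\begin{equation}\label{cluster}
\nu(v\text{ lies in a cluster of diameter}\ge D)\le t^{D/20},\qquad D\ge1 .
\end{equation}

A large contour may create many defects, and small contours which remove them
need not have small weight. We therefore attach such contours to the large
ones. Let $\Gamma$ be a finite compatible family. Its \emph{core} is built in
stages, starting from the large contours. At each stage, the \emph{rim}
consists of the other contours whose boxes meet a box of the core. The rim
contours whose boxes meet a given ball of radius $1$ form a \emph{crowd} if
their total length exceeds $A$. Add all crowds to the core, and repeat until
there is none. Then consider the contours in neither the core nor the rim. A
cluster of these is a \emph{stub} if it meets a box of the rim and has total
length at most $H$. Core, rim and stubs make up the \emph{frozen part} $F$ of
$\Gamma$.

A family equal to its own frozen part is called frozen. A family $\Gamma'$ of
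small contours is \emph{free} for $F$ if
\begin{itemize}
\item[(i)] it is compatible, and shares no vertex with $F$;
\item[(ii)] its boxes meet no box of the core or of a stub;
\item[(iii)] each of its clusters that meets a box of the rim has total length
greater than $H$.
\end{itemize}
The growth of the core inspects only contours whose boxes meet it. So finite
compatible families correspond bijectively to pairs of a frozen $F$ and a free
$\Gamma'$. Also, the construction acts independently on two families at
distance greater than $2$.

Next we sort the frozen part by scale. Let $R_n=4^n$, $S_n=2^n$ and $F_0=F$. At
step $n\ge1$, join two contours of $F_{n-1}$ if their boxes are within distance
$S_n$. Remove the components $O$ with $\diam\bar O\le R_n$, and call them
\emph{aggregates of level} $n$. What is left is the \emph{remainder} $F_n$.

An aggregate of level $n$ is therefore a frozen family which, taken alone, is
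removed in one piece at step $n$. Let $N(O)$ be the $S_n$-neighborhood of
$\bar O$. The \emph{anchor} of $O$ is the lexicographically first site of
$\bar O$. Its \emph{cube} is the ball of radius $2R_n$ about the anchor. The
cube contains $N(O)$ and all cubes of lower level anchored in $N(O)$. Given
$F_n$, the removed aggregates are arbitrary, subject to two conditions:
\begin{equation}\label{compat}
d(\bar O,\bar F_n)>S_l,\qquad d(\bar O,\bar O')>S_{\min(l,l')},
\end{equation}
where $l,l'\le n$ are the levels of $O,O'$. Indeed, under these conditions each
step acts separately on $F_n$ and on each aggregate still present.

\begin{Lem}\label{tail}
Apply this construction to any random finite subfamily of the contours of a
configuration with law $\nu$. If $A$ is large enough, then
$\nu(v\in\bar F_n)\le t^{72HR_n}$ for all $v$ and all $n\ge0$.
\end{Lem}

\begin{proof}
Let $\cC_0$ be the set of all components at step $1$, and let $\cC_n$, $n\ge1$,
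be the set of components which survive step $n$. For $v\in\bar G$ put
$r(v,G)=\max(1,\max_{v'\in\bar G}d(v,v'))$. We show that
\begin{equation}\label{multi}
\nu\big(\text{there are distinct }G_i\in\cC_n\text{ with }v_i\in\bar G_i,\
r(v_i,G_i)\ge D_i\big)\le\prod_it^{c_nD_i}
\end{equation}
for any finite list of sites $v_i$ and numbers $D_i\ge1$. Here $c_0=cAH$ with
$c>0$ absolute, and $c_n=(c_{n-1}-2^{-n})/(1+2^{3-n})$.

Let $G\in\cC_0$, and let $\gamma$ be a core contour of $G$ whose box is at
distance greater than $1$ from those of the large contours. A chain of core
contours with intersecting boxes, added at strictly earlier and earlier stages,
leads from $\gamma$ to a large contour. Follow it until the diameters add up to
at least $1$. Each contour $\gamma'$ met was added with a crowd of length at
least $\max(|\gamma'|,A)$. These crowds are disjoint and belong to $G$. By
\eqref{diam}, a ball of radius $4$ centered in $\bar\gamma$ contains at least
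$AH/4$ bonds of small contours of $G$.

Take as nodes a maximal disjoint family of such balls, together with the boxes
of the large contours of $G$. Every site of $\bar G$ is within distance $10$ of
a node. The nodes carry disjoint sets of broken bonds. A node with $l$ bonds
has $l\ge AH/4$ and diameter at most $32l/(AH)$. So $r(v,G)\ge D$ gives a chain
of distinct nodes, starting near $v$, with jumps at most $22$ and with at least
$c'AHD$ bonds, where $c'$ is absolute. There are at most $C^l$ such chains with
$l$ bonds. Different $G_i$ use different bonds. Now \eqref{peierls} gives
\eqref{multi} for $n=0$.

Let $G\in\cC_n$ and $r(v,G)\ge D$. Then $G$ contains a chain of distinct
$G^1,\dots,G^s\in\cC_{n-1}$, starting at $v$, with jumps at most $S_n$, such
that the integers $D^l=\lfloor\max(1,\diam\bar G^l)\rfloor\ge R_{n-1}$ satisfy
\[
D\le\sum_l(D^l+1+S_n)\le(1+2^{3-n})\sum_lD^l .
\]
Choose $v^l\in\bar G^l$ with $r(v^l,G^l)\ge D^l$. Given the $D^l$, there are at
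most $\prod_lC(D^l)^6$ choices. By \eqref{multi} for $n-1$, each $G_i$
contributes to the union bound a factor at most
\[
t^{c_nD_i}\sum_{s\ge1}\Big(\sum_{D'\ge R_{n-1}}CD'^6\,t^{2^{-n}D'}\Big)^s
\le t^{c_nD_i},
\]
because $2^{-n}D'\ge\sqrt{D'}/2$. This proves \eqref{multi}. Since
$\prod_{n\ge1}(1+2^{3-n})<82$, we can fix $A$ so that all $c_n\ge73H$. Then
$\nu(v\in\bar F_n)\le\sum_{D\ge R_n}CD^3t^{73HD}\le t^{72HR_n}$.
\end{proof}

\section{Restricted ensembles}\label{RE}

Let $a$ be any admissible sequence. For a finite compatible family $\Gamma$,
let $w_0(\Gamma)$ be the factor by which \eqref{weight} changes when the
contours of $\Gamma$ are created in the configuration $a$. For a frozen family
$F$ and a finite set of sites $Q$, put
\begin{equation}\label{Z0}
Z_0(F,Q)=\sum_{\Gamma\text{ free for }F,\ \bar\Gamma\subset Q}
\frac{w_0(F\cup\Gamma)}{w_0(F)} .
\end{equation}
Given activities $w(O)$, put
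\begin{equation}\label{Zn}
Z_n(F,Q)=\sum_{\cO}Z_{n-1}(F\cup\cO,Q)\prod_{O\in\cO}w(O).
\end{equation}
The sum is over sets $\cO$ of aggregates of level $n$, at mutual distances
greater than $S_n$, with $N(O)\subset Q\setminus\bar F$. Thus $Z_n$ is a sum
over the aggregates allowed by \eqref{compat} and over the free contours. The
\emph{renormalized activity} of an aggregate of level $n$ is
\begin{equation}\label{K}
K(O)=w(O)\,\frac{Z_{n-1}(O,N(O))}{Z_{n-1}(\emptyset,N(O))} .
\end{equation}

The \emph{restricted ensemble} of $a$ is defined level by level. For the
aggregates of level $n$ with anchor $v$ we take $w(O)=\chi_{n,v}w_0(O)$, where
$\chi_{n,v}$ is the largest number in $(0,1]$ for which these aggregates
satisfy
\begin{equation}\label{cap}
\sum_OK(O)\le t^{17HR_n}.
\end{equation}
By induction, $w(O)$ and $K(O)$ depend only on the labels of the layers which
meet the cube of $O$.

We shall compare four restricted ensembles at a time. Let $\omega$ be a finite
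word in the letters $2$ and $3$, read as a succession of bands. Choose two
admissible continuations downward, one beginning with a 2-band and one with a
3-band. Choose two continuations upward in the same way. This gives four
sequences $a^{22},a^{23},a^{32},a^{33}$. They agree on the layers of $\omega$
and on two more layers at each end. Below, $\sum'_X$ is a sum over finite sets
of sites modulo horizontal translations.

\begin{Prop}\label{prop}
Let $0<\epsilon<1/4$, let $\lambda$ be small, and let $\beta$ be large.

{\rm(a)} We have $Z_n(F,Q)=\exp\sum_X\Psi^n_X(F,Q)$, the sum being over finite
sets $X$ which meet $Q$. The term $\Psi_X^n$ depends only on $u$, on $Q\cap X$,
on the labels of the layers meeting $X$, and on the contours of $F$ whose boxes
meet $X$, with their roles as core, rim or stub. It respects translations and
the global spin flip, and is independent of $n$ for large $n$. There are
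numbers $\psi_X$, depending on none of these data, such that
\begin{equation}\label{psi}
|\Psi_X^n|\le\psi_X,\qquad\sum_{X\ni v}\psi_Xe^{\diam X}\le2\lambda .
\end{equation}

{\rm(b)} Let $\Psi_X(a)$ be the value for $F=\emptyset$, $Q\supset X$ and $n$
large. It is Lipschitz in $u\in[-1,1]$ with constant $\psi_X$. Up to an error
at most $t^{5/2}\psi_X$, it equals $w_0(\gamma)$ if $X$ is the box of a unit
contour $\gamma$, and $0$ otherwise.

{\rm(c)} Let $3t^2\le u\le5t^2$, and put
\[
W(\omega)=-\sum\nolimits'_X\big[\Psi_X(a^{33})+\Psi_X(a^{22})
-\Psi_X(a^{23})-\Psi_X(a^{32})\big].
\]
For any choice of the continuations, $W(\omega)>0$ in the two cases
\begin{align}
\omega&=2^j,&&0\le j\le(1-\epsilon)j_*,\label{case1}\\
\omega&=2^{j_1}3\,2^{j_2}3\cdots3\,2^{j_r},
&&\epsilon j_*\le j_1,\dots,j_r\le(1-\epsilon)j_* .\label{case2}
\end{align}
For $j_0=\lfloor(1+\epsilon)j_*\rfloor$ we have $W(2^{j_0})<0$ and, if the
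downward continuations are kept fixed,
\begin{equation}\label{decay}
|W(2^j)|\le C(2t^2)^{j-j_0}|W(2^{j_0})|,\qquad j\ge j_0 .
\end{equation}
\end{Prop}

It is essential that $\beta$ does not depend on $r$ in \eqref{case2}. The
proposition is proved in Section~\ref{PP}. In Section~\ref{PT} we show that the
labels of a Gibbs state minimize the restricted free energy, and we find the
minimizers.

\section{Proof of Proposition \ref{prop}}\label{PP}

We use the cluster expansion in the following form.

\medskip\noindent{\bf Convergence theorem.}
{\it Let each element $p$ of a countable set of ``pieces'' have a finite
support $Y_p\subset\Z^3$ and a bound $g_p\ge0$. Suppose that, for some
$\kappa,\eta>0$ and all $v$,
\begin{equation}\label{KP}
\sum_{p:\,Y_p\ni v}g_p\,e^{\kappa\diam Y_p+3\eta|Y_p|}\le\eta .
\end{equation}
Let $V$ be a function on the subsets of a finite set of pieces. Suppose that it
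is multiplicative over components, under intersection of supports, and that
$|V(P)|\le\prod_{p\in P}g_p$. Then $\sum_PV(P)=\exp\sum_X\Psi_X$, where $X$
runs over connected unions of supports. Each $\Psi_X$ is a holomorphic function
of the $V(P)$ supported in $X$. It is bounded by a number $\phi_X$ depending
only on the $g_p$, and
$\sum_{X\ni v}\phi_Xe^{\kappa\diam X+\eta|X|}\le\eta$.}

\medskip
This is the theorem of Koteck\'y and Preiss \cite{KP}, with connected sets of
pieces as polymers. Their hypothesis follows from \eqref{KP} by summing over
spanning trees, starting from the leaves.

We shall need complex parameters. In \eqref{Z0}, replace the factor
$t^{|\gamma|/2}$ of each free contour by $z(\gamma)$. Regard the $K(O)$ as
independent variables, and define $w(O)$ by \eqref{K}. With $\alpha=10^{-3}$,
we allow
\begin{equation}\label{domain}
|u|\le3,\qquad|z(\gamma)|\le t^{\alpha|\gamma|/2},\qquad
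\sum_{O\text{ of level }n,\text{ anchor }v}|K(O)|\le t^{R_n}.
\end{equation}

\begin{Lem}\label{expansion}
Part (a) of the proposition holds on the domain \eqref{domain}, except that
$\Psi^n_X$ now depends also on the $z(\gamma)$ with box in $X$ and the $K(O)$
with cube in $X$. It is holomorphic in $u$ and in these variables.
\end{Lem}

\begin{proof}
Let $\eta_n=100^{-n}\lambda$, $\kappa_0=17$ and
$\kappa_n=\kappa_{n-1}-8n2^{-n}\ge1$. At stage $n$ we obtain
$\Psi^n_X-\Psi_X^{n-1}$ from the Convergence theorem with $\kappa_n,\eta_n$.
Then $\psi_X$ is the sum of the bounds $\phi^n_X$, and \eqref{psi} follows.

For $n=0$ the pieces are the small contours, supported on their boxes. Consider
a free cluster of total length $l$. It changes $N_1$ by at most $Cl$. Since $a$
is admissible, it can remove only defects caused by rim contours whose boxes it
meets. If it meets any, then $l>H$. By \eqref{diam} and connectedness it is
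then covered by $c_1l/H$ balls of radius $1$, with $c_1$ absolute. The rim
contours meeting one such ball have total length at most $A$, so they cause at
most $3A^2$ defects. We fix $H$ so large that $3c_1A^2J_1/(2J_0H)\le\alpha/4$.
The weight of the cluster is then at most $(Ct^{\alpha/4})^l$ in modulus. So we
may take $g_\gamma=(Ct^{\alpha/4})^{|\gamma|}$, and \eqref{KP} holds for small
$t$.

Let $n\ge1$, and for the moment let $\psi_X$ be the sum of the bounds already
obtained. For small $\lambda$ and any aggregate $O$ of level $n$,
\begin{equation}\label{shell}
\sum_{X\cap\bar O\ne\emptyset,\ X\not\subset N(O)}2\psi_X
\le C\lambda R_n^3e^{-S_n}\le1 .
\end{equation}
Divide \eqref{Zn} by $Z_{n-1}(F,Q)$. The term of $\cO$ becomes
$\prod_Ow(O)\prod_Xe^{\delta_X}$, where
$\delta_X=\Psi_X^{n-1}(F\cup\cO,Q)-\Psi_X^{n-1}(F,Q)$. A set $X\subset N(O)$
lies in $Q$ and meets neither $\bar F$ nor any other aggregate. So, by
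\eqref{K} and \eqref{shell},
\[
w(O)\prod_{X\subset N(O)}e^{\delta_X}=K(O)e^{\theta(O)},\qquad|\theta(O)|\le1,
\]
where $\theta(O)$ is holomorphic and depends only on the data in the cube of
$O$. For every other $X$ write $e^{\delta_X}=1+(e^{\delta_X}-1)$, and expand
the product. For these sets $\delta_X=0$ unless $X$ meets an aggregate and
$\diam X>S_n$.

We obtain a sum of the required form, with two kinds of pieces. The first are
the cubes of level $n$, each carrying the sum over the aggregates with its
anchor, with $g=et^{R_n}$. The second are the sets $X$ with $\diam X>S_n$, with
$g=3\psi_X$. Multiplicativity holds because aggregates with disjoint cubes are
at distance greater than $S_n$. The left side of \eqref{KP} is at most
\[
CR_n^3\,t^{R_n}e^{68R_n+C}+6\lambda e^{-8n}\le\eta_n .
\]
The new terms vanish unless $X$ contains a cube of level $n$, so $\Psi_X^n$ is
eventually constant in $n$.
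\end{proof}

By \eqref{cap} the restricted ensemble lies in the domain \eqref{domain}. This
proves (a).

We prove the Lipschitz bound, for all $\Psi_X^n(F,Q)$, by induction on $n$.
Suppose that $\sum_O|K(O;u')-K(O;u)|\le t^{2R_l}|u'-u|$ for each level
$l\le n$ and each anchor. The complex line through the two parameter points,
parametrized by the increment of $u$, stays in \eqref{domain} for increments up
to $2$. The Schwarz lemma gives $\Psi^n_X$ the Lipschitz constant $\psi_X$. At
level $n+1$ it follows that the logarithms of $w_0(O)$, of the ratio in
\eqref{K}, and hence of $\chi_{n+1,v}$, are Lipschitz with constant
$CR_{n+1}^3$. With \eqref{cap}, this gives the hypothesis at level $n+1$.

From now on $u$ is real. Give each layer a complex variable $t_k$, with
$|t_k|\le t^\alpha$. Set $z(\gamma)=t_k^{|\gamma|/2}$ for $\gamma$ in layer
$k$. Multiply the activity $K(O)$ of the restricted ensemble by
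$\prod(t_k/t)^3$, the product being over the layers which meet its cube. There
are at most $5HR_n$ of them, so \eqref{cap} keeps us in \eqref{domain}. We
recover the restricted ensemble when all $t_k=t$.

Only unit contours have degree less than $3$ in these variables. Take all $t_k$
equal. By Cauchy's estimate, the terms of $\Psi_X$ of degree at least $3$ add
up to at most $2t^{3-3\alpha}\psi_X$ at $t_k=t$. This completes the proof of
(b).

We turn to (c). Layer $k$ is \emph{off} if $t_k=0$. A \emph{block} is a pair of
consecutive layers with equal labels. Let $\partial_k$ be the derivative in the
common activity of the unit contours of layer $k$. When that layer is off,
$\partial_k$ extracts the coefficient of $t_k^2$. Write
$\partial_k\Phi=\sum'_X\partial_k\Psi_X(a)$.

\begin{Lem}\label{factor}
{\rm(i)} If two consecutive layers are off, then $Z_n(\emptyset,Q)=Z^-Z^+$.
Here $Z^-$ involves no variable or label above the pair, and $Z^+$ none below
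it.

{\rm(ii)} If $k$ belongs to a block $B$ which is off, then
$\partial_k\Phi=\ell^-(k)\ell^+(k)$. Here $\ell^-(k)$ involves nothing above
$B$, and $\ell^+(k)$ nothing below $B$.

{\rm(iii)} If in addition $k'$ belongs to a block $B'$ above $B$, then
$\partial_k\ell^-(k')=\ell^-(k)M(k,k')$, where $M(k,k')$ involves nothing below
$B$ or above $B'$.

The functions $\ell^\pm$ and $M$ are holomorphic and bounded by $t^{-5\alpha}$.
\end{Lem}

\begin{proof}
An aggregate whose cube meets a layer that is off has activity $0$. For any
other aggregate, the activity and the conditions for being free involve only
its cube. Vertical interactions have range $2$. This gives (i).

In the same way, the coefficient of the activity of the unit contour at a site
$v$ of $B$ is a product $Z_v^-Z_v^+$. The vertical factors of \eqref{weight}
which reach below $B$ go into $Z_v^-$, and those which reach above go into
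$Z_v^+$. The bond inside $B$ is shared equally. So the derivative of $\log Z_n$
in this activity is $(Z_v^-/Z^-)(Z_v^+/Z^+)$.

Say $B$ has labels $++$. Turn off all higher layers. Give them the label $+$ if
$v$ is in the lower layer of $B$, and $-$ if $v$ is in the upper layer. For
this special continuation $Z_v^+/Z^+=e^{\pm u/2}$. Hence $Z_v^-/Z^-$ is itself,
up to this factor, a derivative of $\sum_{X\ni v}\Psi_X^n$. By \eqref{psi} and
Cauchy's estimate it is bounded by $Ct^{-2\alpha}$, and it converges as
$n\to\infty$ and $Q\uparrow\Z^3$. Call the limit $\ell^-(k)$, and define
$\ell^+(k)$ likewise. Horizontal translation invariance gives (ii).

With $B$ and $B'$ off, compute $\partial_k\partial_{k'}\Phi$ in the two orders:
\[
\ell^+(k')\,\partial_k\ell^-(k')=\ell^-(k)\,\partial_{k'}\ell^+(k).
\]
The special continuation above $B'$ gives (iii). Using also the special
continuation below $B$, we see that $|M|\le Ct^{-4\alpha}$.
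\end{proof}

The proof identifies $M(k,k')$. It is the relative weight of a pair of flips in
layers $k$ and $k'$, minus the product of their separate relative weights,
summed over their horizontal displacement. Only the vertical factors lying
between the bottom of $B$ and the top of $B'$ are counted.

Now let $\omega$ be $2^j$ with any $j\ge0$, or a word \eqref{case2}.Distinguish the following blocks $B_0,\dots,B_N$: the two layers just below
$\omega$, the 2-bands of $\omega$, and the two layers just above $\omega$.
Write $B_s=\{p_s,p_s+1\}$, with $p_0=-1$. Let $\Delta\ell^-$ be the value of
$\ell^-$ for the downward continuation by a 3-band, minus its value for the
continuation by a 2-band. Define $\Delta\ell^+$ likewise. When the block of $k$
is off,
\[
\partial_kW=-\Delta\ell^-(k)\,\Delta\ell^+(k).
\]
Only sets $X$ reaching both below $B_0$ and above $B_N$ contribute to $W$.
Hence $|W|\le C$. For the same reason, $-W$ is the limit per unit area of the
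corresponding combination of $\log Z_n(\emptyset,Q)$, as $n\to\infty$ and the
ball $Q$ grows.

We expand the functions
\[
M(k,k'),\qquad\Delta\ell^-(k'),\qquad\Delta\ell^+(k),\qquad W
\]
in $t_{-1},\dots,t_{p_N+1}$, the other variables being equal to $t$. Each has
two \emph{ends}, namely $k$ and $k'$, where a missing $k$ is read as $-2$ and a
missing $k'$ as $p_N+2$. By Lemma~\ref{factor}(i), each vanishes when two
consecutive layers strictly between its ends are off. So in every monomial
$\prod t_l^{n_l}$, the ends and the layers with $n_l>0$ form a chain with steps
$1$ or $2$. Moreover $n_l\ne1$. If the ends are $D$ layers apart, the degree is
therefore $D-2+b$, where the \emph{excess} is
\[
b=\#\{\text{steps of length }1\}+\sum_l(n_l-2)_+ .
\]

A distinguished block strictly between the ends is \emph{thin} if its total
degree is $2$. Otherwise it contributes at least $1$ to $b$. For each of our
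functions $G$, let $\widehat G$ be $t^{2-D}$ times the sum, at $t_l=t$, of the
monomials with no thin block. If $f$ distinguished blocks lie between the ends,
then $D\le5f+6$, and all these monomials have excess at least $f$. By Cauchy's
estimate, for $b\ge\max(f,1)$ those of excess at least $b$ contribute to
$\widehat G$ at most
\begin{equation}\label{excess}
t^{2-D}\,t^{-5\alpha}\,2^{D+1}\,t^{(1-2\alpha)(D-2+b)}\le t^{0.9b}.
\end{equation}

Put $U(k)=t^{-k}\Delta\ell^-(k)$, evaluated in the restricted ensemble. Sort
the monomials by their highest thin block, and apply Lemma~\ref{factor} there.
This gives the exact equations
\begin{align}
U(k')&=\sum_{s<s'}\sum_{k\in B_s}U(k)\widehat M(k,k')
+\widehat{\Delta\ell^-}(k'),\qquad k'\in B_{s'},\label{renew}\\
t^{-p_N-2}W&=-\sum_{s\le N}\sum_{k\in B_s}U(k)\widehat{\Delta\ell^+}(k)
+\widehat W .\label{last}
\end{align}

We compute the leading coefficients. Since $u=O(t^2)$, powers of $e^u$ are
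$1+O(t^2)$ and will be absorbed in the errors. Write $\widehat M$ as a matrix,
with rows indexed by the lower and upper layers of the first block, and columns
by those of the second. The labels are listed from the first block to the
second. We claim:
\begin{align}
{+}{+}{-}{-}\,:&\qquad
\widehat M=\begin{pmatrix}1-x&0\\-t&1-x\end{pmatrix}+o(t),\label{M1}\\
{+}{+}{-}{-}{+}{+}\,:&\qquad
\widehat M=\begin{pmatrix}c&t\\0&c\end{pmatrix}+o(t),
\qquad c\in\mathbb R,\ |c|\le t^{0.9},\label{M2}\\
{+}{+}{-}{-}{-}{+}{+}\,:&\qquad
\widehat M=\begin{pmatrix}0&-1\\0&0\end{pmatrix}+o(1).\label{M3}
\end{align}
Number the layers $1,2,\dots$ in each case.

In \eqref{M1} both flips must be in the same column. Flipping spin $1$, $2$,
$3$ or $4$ alone has weight $x$, $1$, $1$ or $x$ respectively. The pairs
$(1,3)$ and $(2,4)$ have weight $1$, and $(2,3)$ has weight $x^2$. So
$M(1,3)=M(2,4)=1-x$ and $M(2,3)=x^2-1$. The entry $M(1,4)$ vanishes exactly,
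since layers $2$ and $3$ are off.

In \eqref{M2} no aggregate contributes, as cubes are too tall. The diagonal
entries are then equal by reflection, and \eqref{excess} bounds them. The entry
$(2,5)$ has degree at least $3$, hence excess at least $2$. For the entry
$(1,6)$, note that flipping spin $1$ costs a factor $x$ unless spin $3$ is
flipped, and similarly for spins $6$ and $4$. So $M(1,6)$ is $(1-x)^2$ times
the summed covariance of the flips in layers $3$ and $4$. Their weights are
$xt^2$ separately, and $t^4$ together in one column. The term of excess $1$ is
therefore $(1-x)^2(1-x^2)t^4$, while $t^{2-D}=t^{-3}$.

In \eqref{M3} only excess $0$ matters, and it is impossible on the diagonal,
where $D=5$. Spins $3$ and $5$ flip with weight $t^2$ separately and $xt^4$
together. As before, this gives $-(1-x)^3t^4$ for $M(1,7)$. Spin $4$ flips with
weight $x^3t^2$, $x^2t^2$ or $xt^2$, according as none, one or both of spins
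$2$ and $6$ are flipped. This gives $x(1-x)^2t^2=o(t^2)$ for $M(2,6)$. The
claim is proved.

On $B_0$ we may turn off the two layers below, with an error $O(t)$. The labels
are then ${-}{+}{+}{+}$ for the 3-band and ${-}{-}{+}{+}$ for the 2-band.
Flipping the third spin has weight $x^2$ and $1$ respectively, and flipping the
fourth has weight $1$ and $x$. The block $B_N$ is symmetric. Hence
\begin{equation}\label{ends}
U(-1),\ \widehat{\Delta\ell^+}(p_N+1)=-t+o(t),\qquad
U(0),\ \widehat{\Delta\ell^+}(p_N)=1+o(1).
\end{equation}
Finally, $\widehat{\Delta\ell^-}(1)$ and $\widehat{\Delta\ell^+}(p_N-1)$ are
$O(t^{1.8})$, since they have $D=3$ and degree at least $3$.

To solve \eqref{renew}, set
\[
\zeta_s=U(p_s+1)-iU(p_s).
\]
Let $\delta=\frac12\sin\pi\epsilon$. We prove by induction that
$|\zeta_{s+1}|\ge\delta|\zeta_s|$, and we follow the argument of $\zeta_s$ at
the same time. Suppose the inequality holds for smaller indices. By
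\eqref{excess}, in the equation for $\zeta_{s+1}$ the terms with $f\ge1$ add up
to $O(t^{0.9})|\zeta_s|$, and those with $f\ge2$ to $O(t^{1.8})|\zeta_s|$. This
includes the last term of \eqref{renew}, for which $f=s+1$.

If $B_s$ and $B_{s+1}$ are adjacent, \eqref{M1} gives
\begin{equation}\label{ratio}
\zeta_{s+1}/\zeta_s=1-x+O(t^{0.9}).
\end{equation}
If $B_{s-1}$ is also adjacent to $B_s$, then \eqref{M1} and \eqref{M2} give
\[
\zeta_{s+1}=(1-x)\zeta_s+it\re\zeta_s-t\im\zeta_{s-1}+c\,\zeta_{s-1}
+o(t)|\zeta_s| .
\]
By \eqref{ratio} for $s-1$, the right side is
$\big(1-x+\frac c{1-x}+it+o(t)\big)\zeta_s$. Thus
\begin{equation}\label{rotate}
\arg(\zeta_{s+1}/\zeta_s)=t+o(t).
\end{equation}
If instead a 3-band separates $B_s$ from $B_{s+1}$, then \eqref{M3} gives
\begin{equation}\label{reset}
\zeta_{s+1}=\im\zeta_s+o(1)|\zeta_s| .
\end{equation}

By \eqref{ends}, $\arg\zeta_0=o(1)$. Suppose that a run of $j_l$ 2-bands in
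\eqref{case2} begins with argument $o(1)$. By \eqref{ratio} and \eqref{rotate}
it ends with argument $j_lt+o(1)$, and $\sin(j_lt)\ge2\delta$. Then
\eqref{reset} shows that $|\zeta_{s+1}|\ge\delta|\zeta_s|$, and that the next
run again begins with argument $o(1)$. This last error comes from \eqref{reset}
alone, so errors do not accumulate from one run to the next. The induction is
complete.

Insert these estimates in \eqref{last}. The block $B_{N-1}$ contributes
$O(t^{0.9})|\im\zeta_N|+O(t^{1.8})|\zeta_N|$, by \eqref{ratio}. The lower
blocks and $\widehat W$ contribute $O(t^{1.8})|\zeta_N|$. Therefore
\begin{equation}\label{Wformula}
t^{-p_N-2}W=(1+o(1))\im\zeta_N+t\re\zeta_N+o(t)|\zeta_N| .
\end{equation}
In case \eqref{case2}, $\arg\zeta_N=j_rt+o(1)$, so $W>0$.

For $\omega=2^j$ we have $N=j+1$ and $p_N=2j+1$. From \eqref{M1}, \eqref{ends}
and the bound on $\widehat{\Delta\ell^-}(1)$ we get $\arg\zeta_1=2t+o(t)$.
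Hence $\arg\zeta_N=(j+2)t(1+o(1))$. Then \eqref{Wformula} is positive in case
\eqref{case1}, and is less than $-\delta|\zeta_N|$ for $j=j_0$. The sequence
$\zeta_s$ does not depend on $j$, so \eqref{decay} follows from \eqref{ratio}.
This proves Proposition~\ref{prop}.

\section{Proof of Theorem \ref{main}}\label{PT}

We use Proposition~\ref{prop} with $\epsilon/4$ in place of $\epsilon$. A
sequence $a$ is admissible if and only if $m$ has no two adjacent ones. Let $T$
be the shift on such sequences, and define the free energy per layer
\begin{equation}\label{h}
h(m)=-um_0+\sum_{q\ge0}g_q(m),
\end{equation}
where $-g_q$ is the sum $\sum'\Psi_X(a)$ over the sets with lowest layer $0$
and highest layer $q$. Then $g_q$ depends only on $m_0,\dots,m_{q-1}$. Its
modulus and its Lipschitz constant in $u$ are at most $2\lambda e^{-q/H}$. A
\emph{minimizer} is a $T$-invariant probability measure for which the mean of
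$h$ takes its least value $h_*$.

\begin{Lem}\label{minimizer}
The structure of a translation invariant Gibbs state is a minimizer.
\end{Lem}

\begin{proof}
We work with $\nu=\mu(\cdot\mid a)$, and first reduce to a finite volume. Let
$n\ge0$, let $Y$ be a ball of radius at most $8R_n^2$, and let $\Lambda$ be its
$4R_n$-neighborhood. Condition on the clusters not contained in $\Lambda$, and
let $Q$ be $\Lambda$ minus their boxes. By the DLR equations, the other
contours form an arbitrary compatible family $\Gamma$ with
$\bar\Gamma\subset Q$, with probability proportional to $w_0(\Gamma)$.

Run $n$ removal steps on the frozen part of $\Gamma$, treating $Q^c$ as one
more box, which is never removed. Let $F$ be the remainder. If $\chi=1$ at all
levels up to $n$, then by \eqref{compat}
\begin{equation}\label{law}
\text{the conditional probability of $F$ is proportional to }w_0(F)Z_n(F,Q).
\end{equation}

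Let $E_1$ be the event that $Q$ contains the $3R_n$-neighborhood of $Y$. Step
$l$ has range $R_l+S_l$, and $\sum_{l\le n}(R_l+S_l)\le3R_n$. So on $E_1$ the
extra box does not affect the contours whose boxes meet $Y$. Let
$E_2\subset E_1$ be the event that also $\bar F\cap Y=\emptyset$. By
\eqref{cluster} and Lemma~\ref{tail},
\[
\nu(E_2)\ge1-CR_n^6\big(t^{R_n/20}+t^{72HR_n}\big)\ge1/2 .
\]

We now show by induction that $\chi=1$ at every level. Assume this up to level
$n$, and take for $Y$ the cube of level $n+1$ about $v$. Let $O$ have level
$n+1$ and anchor $v$, and let $K_0(O)$ be the value of \eqref{K} for $w=w_0$.
On $E_2$, the family $F\cup O$ is another possible remainder, and it determines
both $F$ and $O$. By \eqref{law} and two applications of \eqref{shell}, its
probability is at least $e^{-2}K_0(O)$ times that of $F$. Its boxes contain
$v$. Lemma~\ref{tail} therefore gives
\[
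\sum_OK_0(O)\le2e^2t^{72HR_n}\le t^{17HR_{n+1}},
\]
that is, $\chi_{n+1,v}=1$.

Next let $a'$ be admissible and equal to $a$ outside a finite interval
$\mathcal J$ of layers. Take for $Y$ the ball of radius $L=R_n^2$ about the
origin, and let $n\to\infty$. Let $\Pi_r$ be the union of the columns through
the ball of radius $r$. Flip the spins of $\Pi_{L-1}$ in the layers where
$a'\ne a$. This creates a family $\Sigma$ of square contours, of total length
$O(L)$, and no defect. Obtain $Q'$ from $Q$ by removing the sites of the layers
$\mathcal J$ outside $\Pi_{L-2}$.

On $E_2$, add $\Sigma$ to each family counted in $Z'_n(F,Q')$, the restricted
partition function for the labels $a'$. The resulting families are distinct,
also for different $F$, since $F$ is recovered after deleting $\Sigma$. As
$\chi\le1$, their total weight is at least $w_0(\Sigma)w_0(F)Z_n'(F,Q')$. Their
total probability is at most $1$. So for some $F,Q$ in $E_2$,
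\[
w_0(\Sigma)\,Z_n'(F,Q')/Z_n(F,Q)\le2 .
\]
Expand the ratio by Proposition~\ref{prop}(a). Only sets $X$ meeting both $Q$
and the layers $\mathcal J$ contribute. Those not contained in
$Y\cap\Pi_{L-2}$ give $O(LR_n)=o(L^2)$, by \eqref{psi}. Taking logarithms and
dividing by the area, we find
\[
\sum_k\big[h(T^km')-h(T^km)\big]\ge0 .
\]

Finally, choose $a'$ to agree with any prescribed admissible sequence on a long
interval, joined to $a$ within a bounded number of layers at each end. Dividing
by the length of the interval shows that the mean of $h$ is $h_*$.
\end{proof}

It remains to find the minimizers. A \emph{subaction} is a continuous function
$\varphi$ of $m_0,m_1,\dots$ such that
$\bar h=h-h_*+\varphi-\varphi\circ T\ge0$. One is given, on one-sided
sequences, by
\begin{equation}\label{sub}
\varphi(m)=\inf\Big\{\sum_{0\le k<n}(h-h_*)(T^km'):\ n\ge0,\ T^nm'=m\Big\}.
\end{equation}
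The sums are bounded below, because an admissible word followed by $0$ can be
repeated periodically. By the decay of the $g_q$, the functions \eqref{sub} are
bounded and equicontinuous, uniformly in $u$.

A two-sided sequence is \emph{calibrated} by $\varphi$ if $\bar h$ vanishes on
its orbit. An invariant measure is a minimizer if and only if its support is
calibrated, whatever the subaction. Since $\bar h\ge0$ and the terms in
$\varphi$ telescope, calibrated sequences have two properties.
\begin{itemize}
\item[(P1)] Replacing a finite word by another one, of any length, with an
admissible result, cannot decrease $\sum_k(h-h_*)(T^km)$.
\item[(P2)] If $W(\omega)>0$ for all continuations, then the band words
$3\omega3$ and $2\omega2$ cannot both occur in sequences calibrated by the same
subaction.
\end{itemize}
For (P2), exchange the parts of the two sequences above $\omega$. The sum of
$\bar h$ over the two new sequences would be $-W(\omega)<0$.

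\begin{Lem}\label{bands}
A calibrated sequence has no 2-band if $u\le3t^2$, only 2-bands and 3-bands if
$u\ge3t^2$, and only 2-bands if $u\ge5t^2$. None of its gaps exceeds
$(1+\epsilon)j_*$.
\end{Lem}

\begin{proof}
A unit contour has weight $t^2$ in an end layer of a band of length at least
$3$, and weight $O(xt^2)$ elsewhere. So, by Proposition~\ref{prop}(b), a 2-band
contributes $-u$ to $\sum h$ and a longer band contributes $-u-2t^2$. The error
is $o(t^2)$ per layer, and also $o(t^2)$ for the insertion or deletion of one
layer.

If $u\le3t^2$, it follows that $h_*\ge-\frac53t^2+o(t^2)$. Lengthening a 2-band
changes the sum in (P1) by $-2t^2-h_*+o(t^2)<0$. If $u\ge3t^2$, comparison with
$\ph3$ gives $h_*\le-\frac53t^2+o(t^2)$. Shortening a band of length at least
$4$ changes the sum by $h_*+o(t^2)<0$. If $u\ge5t^2$, comparison with $\ph2$
gives $h_*\le-\frac52t^2+o(t^2)$. Shortening a 3-band changes the sum by
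$2t^2+h_*+o(t^2)<0$.

Now let $3t^2\le u\le5t^2$, and suppose that there is a gap $j'>j_0$. Let $E_j$
be the change in the sum when this gap is replaced by $j$. Then $E_j\ge0$ and
$E_{j'}=0$. We have $E_j-2E_{j+1}+E_{j+2}=W(2^j)$, with continuations
independent of $j$. By \eqref{decay},
\[
E_j=c_1+c_2j+\sum_{l\ge j}(l-j+1)W(2^l)
\]
for some $c_1,c_2$, and $c_2\ge0$ because $E_j\ge0$. The last sum is
$(1+o(1))W(2^{j_0})<0$ for $j=j_0$, and $o(|W(2^{j_0})|)$ for $j>j_0$. Hence
$E_{j_0}<E_{j'}=0$, a contradiction.
\end{proof}

From now on $3t^2\le u\le5t^2$. The two lemmas give the first assertion of (1).
They also show that an ergodic Gibbs state has density either $1/2$ or at most
$\rho_{(1+\epsilon)j_*}$. By \eqref{peierls}, the label $a_k$ is approximated
in probability, uniformly in $u$ and $\mu$, by local functions: erase the
contours inside a large square and read the central spin. So the density is
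continuous under weak limits. The set of $u$ admitting a state of density $1/2$
is therefore closed, and so is the set admitting a state of density at most
$\rho_{(1+\epsilon)j_*}$. They cover the window, and each contains one of its
endpoints. So they intersect, and (1) is proved.

Call a density $\rho_j$ \emph{central} if
$\epsilon j_*/2\le j\le(1-\epsilon/2)j_*$. Call it \emph{regular} if it is
central, or if $j$ is an integer in $[1,(1-\epsilon/2)j_*]$. Given a rational
density $n/q$ in lowest terms, call a word of length $q$ in $m$ \emph{heavy} if
it has more than $n$ ones, and \emph{light} if it has fewer.

\begin{Lem}\label{sturm}
A minimizer of regular density $\rho$ equals $\St_\rho$. If $\rho$ is central,
there is no other minimizer. If $\rho$ is rational, the sequences calibrated by
one subaction cannot contain both a heavy and a light word.
\end{Lem}

\begin{proof}
Fix a subaction and write $\rho=\rho_j$. Some calibrated sequence has a gap at
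most $j$. Let $l$ be the smallest gap that occurs. By (P2) and \eqref{case1},
the word $2^{l+2}$ does not occur. So all runs of 2-bands have length $l$ or
$l+1$, and $l\le j\le l+1$.

If $j$ is an integer, all gaps under the minimizer must equal $j$. Moreover,
either all calibrated gaps are at least $j$, which excludes light words, or all
are at most $j$, which excludes heavy words.

Let $\rho$ be central. A set of binary words, closed under taking factors, is
\emph{balanced} if the numbers of ones in two words of equal length differ by
at most $1$. If it is not balanced, it contains $0y0$ and $1y1$ for some word
$y$ \cite[Prop.~2.1.3]{Lo}. In calibrated sequences, which contain neither $11$
nor $000$, such a pair would be a pair of band words $3\omega3$ and $2\omega2$,
with $\omega$ as in \eqref{case2}. By (P2) the calibrated words are therefore
balanced. In particular all minimizers have density $\rho$.

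Define $s_k$ by $s_0=0$ and $s_{k+1}-s_k=m_k$. Under any minimizer,
$s_k-s_{k'}$ takes at most two consecutive values and has mean $(k-k')\rho$. So
it differs from that mean by less than $1$. Put $\theta=\sup_k(s_k-k\rho)$. The
shift adds $\rho$ to $\theta$ modulo $1$. Hence $\theta$ is uniform, on the
circle if $\rho$ is irrational, and on the multiples of $1/q$ if $\rho=n/q$. It
follows that $s_k=\lfloor k\rho+\theta\rfloor$ almost surely.
\end{proof}

The densities of the minimizers at $u$ form a closed interval $\mathcal D(u)$,
and the graph of $\mathcal D$ is closed. Thus $\mathcal D$ has the intermediate
value property. By Lemma~\ref{bands}, $\mathcal D(3t^2)=\{1/3\}$ and
$\mathcal D(5t^2)=\{1/2\}$.

\begin{Lem}\label{plateau}
If $\rho$ is regular and rational, then $\mathcal D(u)=\{\rho\}$ on a nonempty
open interval.
\end{Lem}

\begin{proof}
Otherwise, by connectedness, some $u$ lies in the closure of the set where
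$\max\mathcal D>\rho$ and in the closure of the set where
$\min\mathcal D<\rho$. Then $\rho\in\mathcal D(u)$. A minimizer of larger
density charges a heavy word, and one of smaller density charges a light word.
Passing to limits in \eqref{sub}, we obtain subactions $\varphi_\pm$ at $u$ and
sequences $m^\pm$ calibrated by them, where $m^+$ contains a heavy word and
$m^-$ a light word.

If some minimizer at $u$ has density different from $\rho$, its support is
calibrated by both subactions and contains a heavy or a light word. This
contradicts Lemma~\ref{sturm}. So $\St_\rho$ is the only minimizer at $u$. Its
support is a periodic orbit, on which $\varphi_+-\varphi_-$ is constant. The
orbit of $m^+$ accumulates on it in both directions, since its two limit sets
carry minimizers. Telescoping between such times shows that $\sum\bar h$,
formed with $\varphi_-$, vanishes along $m^+$. Then $\varphi_-$ calibrates both
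$m^+$ and $m^-$, which again contradicts Lemma~\ref{sturm}.
\end{proof}

Lemmas~\ref{minimizer}, \ref{sturm} and \ref{plateau} prove (2). For (3), write
\[
\int h\,d\St_\rho=-u\rho+\sum_qG_q(\rho,u),\qquad G_q=\int g_q\,d\St_\rho .
\]
The word $m_0\cdots m_{q-1}$ is determined by the position of $\theta$ among
the points $0,-\rho,\dots,-q\rho$ of the circle. So $G_q$ is continuous in
$\rho$, and affine between consecutive fractions with denominators at most $q$.
Its slope, and the Lipschitz constant of that slope in $u$, are bounded by
$2\lambda q(q+1)e^{-q/H}$. We take $\lambda$ so small that these bounds add up
to at most $1/2$. Then every slope in $\rho$ decreases with $u$, at a rate at
least $1/2$. Consequently, if $\St_\rho$ is a minimizer at $u$ and
$\St_{\rho'}$ at $u'$,
\begin{equation}\label{mono}
(\rho'-\rho)(u'-u)\ge0 .
\end{equation}

Let $u_1$ be the least $u$ with $\rho_{\epsilon j_*}\in\mathcal D(u)$, and
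$u_2$ the greatest with $\rho_{(1-\epsilon)j_*}\in\mathcal D(u)$. By
Lemma~\ref{sturm} and \eqref{mono}, $u_1<u_2$. Put $I=[u_1,u_2]$. Suppose that
$\mathcal D(u)$ contained a value above $\rho_{(1-\epsilon)j_*}$ for some
$u\in I$. Then $u<u_2$, and a central density above $\rho_{(1-\epsilon)j_*}$
would be attained in $[u_1,u]$, contrary to \eqref{mono}. Values below
$\rho_{\epsilon j_*}$ are excluded likewise.

So on $I$ there is a unique minimizer $\St_{\rho(u)}$, and the model is in this
phase by Lemma~\ref{minimizer}. The function $\rho(u)$ is continuous because
its graph is closed, and nondecreasing by \eqref{mono}. The intervals given by
Lemma~\ref{plateau} for its rational values lie in $I$, again by \eqref{mono}.

Suppose that $\rho(u)$ lies strictly between two given consecutive fractions
with denominators at most $q$. There the function $-u\rho+\sum_{q'\le q}G_{q'}$
is affine in $\rho$, and the rest of the sum has Lipschitz constant at most
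$Cq^2e^{-q/H}$. As $\rho(u)$ is an interior minimum, the slope of the affine
part is at most $Cq^2e^{-q/H}$ in modulus. This confines $u$ to an interval of
length $Cq^2e^{-q/H}$. Letting $q\to\infty$, we see that each irrational value
is taken once. Also, for every $q$, the set where $\rho(u)$ is irrational is
covered by $q^2$ such intervals. So it has Hausdorff dimension zero, and (3) is
proved.

Finally let $\rho(u)$ be irrational. The average of a periodic Gibbs state over
its translates is translation invariant, so its labels are almost surely not
periodic. If the state were extremal, its labels, being tail measurable, would
be deterministic and hence periodic. This proves (4), and Theorem~\ref{main}.

\end{document}
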